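\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\orb}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Stable quantum unique ergodicity on orbit spaces]{Stable quantum unique ergodicity on orbit spaces.\\ On the distribution of the invariant eigenfunctions\\ of a Laplace operator}
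\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a compact Lie group $G$ act on a closed manifold $M$, possibly with singular orbits, and suppose that $\dim M$ is large compared with $\dim G$ and with a given integer $k$. We show that there is one invariant function $u\in C^k(M)$ such that, for \emph{every} smooth invariant metric $g$, \emph{all} invariant Laplace eigenfunctions of $e^{2u}g$ equidistribute on the reduced phase space. No assumption is made on the reduced geodesic flow. Thus quantum unique ergodicity can hold on a whole dense convex cone of metrics. Almost every sample of a Gaussian field can be taken for $u$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Weyl's law, in its microlocal form, says that the eigenfunctions of an elliptic operator fill phase space evenly on average. Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Ze,CdV} showed that most individual Laplace eigenfunctions do so if the geodesic flow is ergodic. Rudnick and Sarnak \cite{RS} conjectured that in negative curvature there are no exceptions, a property called quantum unique ergodicity. It holds for Hecke eigenfunctions on compact arithmetic surfaces \cite{Li}, but it does not follow from ergodicity \cite{Ha}. We study this property in the presence of symmetries, and ask whether it can be stable under changes of the metric.

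Let $M$ be a closed connected manifold of dimension $n$ with a smooth action of a compact Lie group $G$, whose principal orbits have dimension $\kappa$. The fiber of the zero level $\Omega\subset T^*M$ of the momentum map at $x$ is the conormal space of $G\cdot x$. Over the union of the principal orbits, $\Omega$ carries the measure $d\Omega=d\xi\,dx/\vol(G\cdot x)$. It lifts the symplectic volume of $\Omega/G$, and so does not depend on the invariant metric used to write it. For an invariant metric $g$, let $\omega_g$ be the probability measure proportional to $\delta(|\xi|_g^2-1)\,d\Omega$. We call $g$ \emph{quantum uniquely ergodic on $M/G$} if
\begin{equation}\label{eq:que}
\langle\phi_j,A\phi_j\rangle\longrightarrow\int\sigma_A\,d\omega_g
\end{equation}
for every classical pseudodifferential operator $A$ of order $0$, with principal symbol $\sigma_A$, and every sequence of normalized invariant eigenfunctions whose eigenvalues tend to infinity.

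The leading term of Weyl's law in this setting is due to Donnelly \cite{Do} and Br\"uning--Heintze \cite{BH}. Ramacher \cite{Ra} obtained a remainder estimate for actions with singular orbits. From it, K\"uster and Ramacher \cite{KR} deduced \eqref{eq:que} along a subsequence of density one, in each isotypic component, provided that the reduced flow is ergodic. They also asked for a symmetry-reduced form of quantum unique ergodicity.

Our main result is Theorem \ref{thm:main}. It implies that there is an absolute constant $C$ with the following property.

\medskip
\noindent\emph{If $n\geq C(k+\dim G+1)^2$, there is an invariant function $u\in C^k(M)$ such that $e^{2u}g$ is quantum uniquely ergodic on $M/G$ for every smooth invariant metric $g$.}
\medskip

The function $u$ is random, and the order of the quantifiers matters. The exceptional null set does not depend on $g$. One may therefore choose $g$ after seeing $u$, and tune it at infinitely many frequencies, without producing an exceptional sequence of eigenfunctions. Nor can eigenfunctions concentrate on the singular strata, although these are invariant under the reduced flow. The constant $C$ is large, and we have not computed it. We treat only the trivial isotypic component. The finite smoothness of $u$ cannot be avoided, see Remark \ref{rem:smooth}, and the result has no bearing on the conjecture of \cite{RS} for smooth metrics.

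Let us describe the difficulties. At frequency $h^{-1}$, the part of $u$ that oscillates on the scale $h$ has size about $h^\alpha$, where $\alpha>k$. It scatters waves in all directions, but only after a time of order at least $h^{1-2\alpha}$. Fourier integral operators give no information at such times, and nothing is known about the recurrence of the flow. We first prove a local Weyl law for the resolvent that reaches beyond this time. A wave issuing from a point crosses about $h^{-cn/\alpha}$ regions, in which it picks up independent phases. For large $n$, the resulting cancellation outweighs any recurrence. Next we show that the energy density obeys a closed kinetic equation, which has a spectral gap. The gap rests on a non-degeneracy property of invariant waves that is uniform up to the singular orbits, and which we obtain by blowing up the action along successive slices. This confines the non-equidistributed states to a subspace of small relative dimension, and a matrix concentration inequality shows that no eigenfunction stays near that subspace. All these estimates fail with probability at most $\exp(-h^{-c})$, and they apply to quasimodes. This is enough to treat all metrics $g$ at once.

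Section \ref{sec:gen} fixes the setting. Section \ref{sec:short} studies the short-time part of the resolvent and the singular orbits. The local Weyl law and the kinetic equation occupy Sections \ref{sec:MT1} and \ref{sec:MT2}. The main result is proved in Section \ref{sec:MR}, and Section \ref{sec:app} gives applications.

Randomness has been used before to produce equidistribution. Zelditch \cite{Ze2} considered random bases of spherical harmonics. Chatterjee and Galkowski \cite{CG} made Laplacians quantum uniquely ergodic by small perturbations, which are built from the given eigenfunctions and are not differential operators. Ingremeau and Vogel \cite{IV} improved sup-norm bounds under random perturbations in negative curvature. In the opposite direction, typical Gevrey perturbations of integrable systems are not quantum ergodic \cite{Go}. Our Gaussian conformal factors are of the kind studied in \cite{CJW}. Section \ref{sec:MT1} combines spectral averaging, which goes back to Wegner \cite{We}, with Stein's method for concentration \cite{Ch}. The kinetic equation is a version of the $T$-equation of Erd\H os, Knowles, Yau and Yin \cite{EKYY}. Its derivation by Gaussian integration by parts and concentration follows Black, Drogin and Hern\'andez \cite{BDH}. The idea that one rough sample can serve a whole class of equations comes from path-by-path regularization by noise \cite{CaG}.

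\section{Generalities}\label{sec:gen}

\subsection*{The conformal factor}
Put $q=\dim G$. Throughout the paper, $C_0$ is a sufficiently large absolute constant, and
\begin{equation}\label{eq:range}
\alpha\geq C_0(q+1),\qquad n\geq C_0\alpha^2 .
\end{equation}
Laplacians are non-negative. Fix a smooth invariant metric $g_0$ and a real orthonormal basis $e_j$ of $L^2(M,g_0)^G$ with $\Delta_{g_0}e_j=\mu_j^2e_j$. With independent standard Gaussians $z_j$, set
\begin{equation}\label{eq:u}
u=\sum_j z_j(1+\mu_j)^{-s}e_j,\qquad s=\alpha+n/2 .
\end{equation}
The Cameron--Martin space of $u$ is $H^s(M)^G$. Write $u_{\leq F}$ for the sum over $\mu_j\leq F$. Since $\sum_{\mu_j\leq F}|\nabla^le_j(x)|^2\leq C_lF^{n+2l}$ for $F\ge1$, almost surely $u\in C^k$ for all $k<\alpha$. Moreover, $\|u-u_{\leq F}\|_{C^2}$ has Gaussian tails at the scale $F^{2-\alpha}\log F$.

Let $g$ be any smooth invariant metric, $\Delta=\Delta_g$, and $c_n=(n-2)/2$. Put
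\[
H(u)=h^2\Delta-Q(u),\qquad Q(u)=e^{2u}+h^2\big(c_n\Delta u-c_n^2\langle\nabla u,\nabla u\rangle\big).
\]
A computation gives
\begin{equation}\label{eq:conj}
H(u)\,e^{c_nu}\phi=e^{(c_n+2)u}(h^2\Delta_{e^{2u}g}-1)\phi .
\end{equation}
The derivative of $Q$ is $Q'(u)v=2e^{2u}v+c_nh^2\Delta v-2c_n^2h^2\langle\nabla u,\nabla v\rangle$. We write
\[
H=H(u),\qquad u_*=u_{\leq h^{-1/4}},\qquad H_*=H(u_*),\qquad p=h^{q+1},\qquad\beta=h^{1/(30\alpha)} .
\]
By \eqref{eq:range} we may assume $\beta^{n/200}\leq h^{30\alpha}$.

\subsection*{Conventions}
We fix $L$ and work on the event $\|u_*\|_{C^2}\leq L$. A statement holds \emph{overwhelmingly} if the probability that it fails on this event is at most $\exp(-h^{-c})$ for small $h$, where $c>0$ depends only on $n$ and $\alpha$. Multiplicative constants and the threshold for $h$ may depend on the action, on $\alpha$ and on $L$. They are uniform for $g$ in any set of metrics that is compact in $C^\infty$. Errors $O(h^\infty)$ are usually omitted.

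The letter $\eps$ stands for a bound $h^{c\alpha}$ with an \emph{absolute} $c>0$, which decreases finitely many times. If $C_0$ is large, the product of $\eps$ with an absolute power of $p^{-1}$ is again of this form. For instance, $\|u-u_*\|_{C^2}\leq\eps$ overwhelmingly.

Three standard facts will be used without comment. An overwhelming statement remains so after conditioning, outside an exceptional set of the same kind. For variables whose $L^l$-norms are polynomially bounded for $l\leq h^{-c}$, overwhelming bounds are equivalent to bounds in $L^l$ with $l=h^{-c'}$ and $c'$ small. Finally, an overwhelming bound that holds for each value of a parameter, such as a point of $M$, holds for all values at once, because all our quantities have polynomial Lipschitz constants.

Let $F$ be a smooth function of a standard Gaussian vector, with values in matrices of size at most $h^{-C}$. Pisier's Gaussian Poincar\'e inequality \cite[Theorem 2.2]{Pi} and the non-commutative Khintchine inequality \cite[Section 9.8]{Pi2} give, for $l\geq\log(1/h)$,
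\begin{equation}\label{eq:conc}
\big\|\,\|F-\E F\|\,\big\|_{L^l}\leq C\sqrt l\,\|\mathcal V\|_{L^l},\qquad
\mathcal V^2=\Big\|\sum_j\partial_jF\,\partial_jF^*\Big\|+\Big\|\sum_j\partial_jF^*\,\partial_jF\Big\| .
\end{equation}

\subsection*{Kernels and local norms}
Norms and kernels refer to the measure $d\mu=h^{-n}d\vol_g$, whose total mass is of order $N=h^{-n}$. Scalar products are antilinear in the first variable. Let $P$ be the projection onto the space $\HH$ of invariant functions. Operators on $\HH$ are extended by zero to $L^2(M)$.

Let $K=\chi_1(h^2\Delta)$, where $\chi_1\in C_c^\infty(\R,[0,1])$ equals $1$ on $[0,2e^{2L+4}]$. Let $k_y$ be the kernel of $K$ as a function of its first variable. It is real. For a bounded operator $X$ we write
\[
X(x,y)=\langle k_x,Xk_y\rangle,\qquad \|X\|_\loc=\sup_{x,y}\|w_xXw_y\|,\qquad w_y=\big(1+d(\cdot,y)/h\big)^{-n}.
\]
Thus $X(x,y)$ is the kernel of $KXK$, and $\|KXK\|_\loc\leq C\sup|X(x,y)|$. A function is \emph{band-limited} if its spectrum with respect to $h^2\Delta$ is bounded, up to $O(h^\infty)$. This property is preserved by products, and it implies Bernstein's inequalities for the derivatives $h\nabla$.

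The coefficients of $H_*$ are smooth at the scale $h^{1/4}$, and $H_*$ is elliptic on the microsupport of $1-K$. By the semiclassical calculus \cite{Zw} there are pseudodifferential operators $E_1$, of order $-2$, and $E_2=1-H_*E_1$, of compact microsupport, such that
\begin{equation}\label{eq:ell}
1-K=E_1H_*,\qquad H_*K=E_2H_* .
\end{equation}
The operators $K,E_1,E_2$ remain uniformly bounded after conjugation by $w_y^{\pm1}$.

\section{Compact group actions and the short-time resolvent}\label{sec:short}

\subsection*{Propagation for short times}
We need a dispersive estimate that tolerates oscillations of the potential almost down to the wavelength.

\begin{lemma}\label{lem:prop}
Let $b=h^\vartheta$ with $0<\vartheta<1/10$. Let $Q$ be real, with $|Q|\leq C$ and $|\nabla^jQ|\leq C_j(b^2/h)^{j-1}$ for $j\geq1$. Put $U(t)=e^{-it(h^2\Delta-Q)/h}$. Then
\begin{align}
\big\|(1+d(\cdot,y)/h)^l\,U(t)k_y\big\|&\leq C_l(1+t/h)^l,&&t\geq0,\ l\in\mathbb N,\label{eq:speed}\\
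\|\1_{B(x,bt)}U(t)k_y\|&\leq Cb^{n/4},&&hb^{-3}\leq t\leq b.\label{eq:disp}
\end{align}
\end{lemma}

\begin{proof}
The group $U(t)$ commutes with an elliptic operator, so it is uniformly bounded on all semiclassical Sobolev spaces. Commuting a smooth version of the weight with $h^2\Delta$ lowers $l$ by one. Induction gives \eqref{eq:speed}.

For \eqref{eq:disp}, use normal coordinates at $y$. Split $k_y$ smoothly into $O(b^{-n})$ pieces $k_{\xi_0}$, whose semiclassical Fourier transforms are supported in cubes of side $O(b)$ about the points $\xi_0\in b\mathbb Z^n$. A sum of $l$ pieces has norm $O((lb^n)^{1/2})$. Let $\ell=b^{-1/8}$, and for $0\leq t'\leq t$ let $A_{t'}$ be the quantization of
\[
a_{t'}(x,\xi)=\chi\Big(\frac{x-2t'\xi_0}{\ell^2bt},\frac{\xi-\xi_0}{\ell b}\Big),
\]
where $\chi\in C_c^\infty$ equals $1$ near $0$. In $a_{t'}$ and in $\nabla Q$, an $x$-derivative costs at most $b^2/h$, and a $\xi$-derivative at most $1/b$. Symbolic expansions therefore proceed in powers of $b$. We have $(1-A_0)k_{\xi_0}=O(h^\infty)$.

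On $\supp a_{t'}$ the Hamiltonian field satisfies $\dot x-2\xi_0=O(\ell b)$ and $\dot\xi=O(1)$. Since $t\leq b$, it follows that $\partial_{t'}A_{t'}+\frac ih[h^2\Delta-Q,A_{t'}]$ is $(t\ell)^{-1}$ times an operator with bounded symbol, microsupported in $\supp da_{t'}$. Let $A'_{t'}$ be built from a cutoff $\chi'$ such that $\chi=1$ near $\supp\chi'$. Duhamel's formula gives
\[
\sup_{t'}\|(1-A_{t'})U(t')k_{\xi_0}\|\leq C\ell^{-1}\sup_{t'}\|(1-A'_{t'})U(t')k_{\xi_0}\|+O(h^\infty).
\]
By iteration, $U(t)k_{\xi_0}=O(h^\infty)$ outside $B(2t\xi_0,C\ell^2bt)$. Only $O(\ell^{2n})$ pieces reach a given ball of radius $bt$, and their sum has norm $O(b^{3n/8})$.
\end{proof}

\subsection*{Orbits at small scales}
Let $d\gamma$ be the Haar probability measure of $G$, and let $\orb(x,r)$ be the measure of $\{\gamma:d(\gamma x,x)<r\}$.

\begin{lemma}\label{lem:orbits}
\emph{(a)} One has $\orb(x,tr)\leq Ct^q\orb(x,r)$ for all $x$, $r>0$ and $t\geq1$. In particular $\orb(x,h)\geq ch^q$.

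\emph{(b)} Let $x_j\in M$ and $h_j\to0$. Take normal coordinates at $x_j$, dilated by $h_j^{-1}$, and assign to $\gamma$ its $1$-jet at the origin. Along a subsequence, the images of $d\gamma/\orb(x_j,h_j)$ converge vaguely to a Haar measure of a group $V\cdot G'$ of Euclidean motions. Here $V$ is a vector space of translations, $G'$ is a compact group normalizing $V$, and $\dim V+\dim G'\leq q$.
\end{lemma}

\begin{proof}
Let $G_1$ be the stabilizer of a point $x_0$, let $\mathcal N$ be the normal space to its orbit, and let $\mathfrak m$ be a $G_1$-invariant complement of the Lie algebra of $G_1$. By the slice theorem \cite{Br}, $(X,v)\mapsto e^X\exp_{x_0}v$ is a chart modelled on $\mathfrak m\times\mathcal N$. The elements that move a point $(0,v)$ only slightly are the $e^X\gamma_1$ with $X$ small and $\gamma_1\in G_1$, and $d\gamma$ is a smooth positive multiple of $dX\,d\gamma_1$. This reduces (a) near $G\cdot x_0$ to the linear action of $G_1$ on $\mathcal N$, and then, by dilation, to its action on the unit sphere. Compactness and induction on the dimension of the manifold prove (a).

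In (b) we may assume that $x_j=(0,v_j)\to x_0$. Within distance $O(h_j)$ of $x_j$, the relevant elements act by
\[
e^X\gamma_1\cdot(X',v)=(X+\mathrm{Ad}(\gamma_1)X',\gamma_1v)+O(h_j^2),
\]
with an error $O(h_j)$ in the derivative. Thus $\mathfrak m$ becomes a group of translations. If $|v_j|/h_j$ is bounded along a subsequence, then $G_1$ converges to a compact group of motions, and we are done. Otherwise we repeat the argument for the action of $G_1$ on the unit sphere of $\mathcal N$, at the points $v_j/|v_j|$ and the scales $h_j/|v_j|\to0$. The dimension drops each time, so the process stops. The last stabilizer preserves all the spaces of translations obtained on the way.
\end{proof}

\subsection*{The short-time resolvent}
Define
\[
\theta(t)=(1+i\beta^2t/h)^{-n},\qquad
\psi(t)=\frac{1-\theta(t)^2}{t}=\frac{i\beta^2}h\sum_{j=1}^{2n}(1+i\beta^2t/h)^{-j},\qquad \Psi=\psi(H_*)P .
\]
Then $\|\Psi\|\leq h^{-1}$, and $\Psi$ depends on $u$ only through $u_*$. For a symbol $a$, let $\langle a\rangle_{u}$ be its average with respect to $\delta(|\xi|_g^2-e^{2u})\,d\Omega$.

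\begin{proposition}\label{prop:Psi}
\emph{(a)} One has $|\Psi(x,y)|\leq C$.

\emph{(b)} Fix $C_1$. Let $X$ be a real invariant vector field that is normal to the orbits and satisfies $|h\nabla X|\leq C_1|X(x)|$ on $B(x,h)$. Let $t\in\R$ and $\mathcal L=hX+t$. Then, for small $h$,
\[
(\mathcal L\otimes\mathcal L)\Im\Psi\,(x,x)\geq2p\,(|X(x)|^2+t^2).
\]
In particular $\Im\Psi(x,x)\geq2p$ for all $x$.

\emph{(c)} Let $A$ be an invariant semiclassical pseudodifferential operator of compact microsupport, with principal symbol $a$. Then, uniformly in $u_*$,
\[
\tau_0(A):=\frac{\tr(KAK\Im\Psi)}{\tr(K^2\Im\Psi)}=\langle a\rangle_{u_*}+o(1).
\]
\end{proposition}

\begin{proof}
We have $\psi(H_*)=i\int_0^\infty e^{-itH_*}\varpi(ht/\beta^2)\,dt$, where $\varpi(t)=e^{-t}\sum_{j<2n}t^j/j!$. Times $t\geq\beta/h$ contribute $O(h^\infty)$. For $t\leq\beta^{-3}$, freeze the coefficients at $y$. In normal coordinates at $y$, Duhamel's formula gives
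\[
e^{-itH_*}(x,y)=(2\pi)^{-n}\int e^{i\langle x,\xi\rangle/h-it(|\xi|^2-\rho)}\chi_1(|\xi|^2)^2\,d\xi+O(h^{1/2}),\qquad\rho=e^{2u_*(y)},
\]
and the integral is $O((1+t)^{-n/2})$. For $\beta^{-3}\leq t\leq\beta/h$ use \eqref{eq:disp} with $b=\beta$. In both ranges $|e^{-itH_*}(x,y)|\leq C(1+t)^{-2q-3}$. Using \eqref{eq:speed} for $t^2\leq d(x,y)/h$, we obtain
\begin{equation}\label{eq:decay}
|\psi(H_*)(x,y)|\leq C\big(1+d(x,y)/h\big)^{-q-1}.
\end{equation}
By dominated convergence, $\Im\psi(H_*)(\exp_y hz,y)$ differs by $o(1)$, locally uniformly in $z$, from
\[
\mathcal J_\rho(z)=\pi(2\pi)^{-n}\int e^{i\langle z,\xi\rangle}\delta(|\xi|^2-\rho)\,d\xi .
\]
The kernels are band-limited, so both statements extend to their derivatives $h\nabla$. They also extend to the composition with $A$, which inserts the factor $a(y,\xi)$. Now $\Psi(x,y)=\int_G\psi(H_*)(\gamma x,y)\,d\gamma$, and (a) follows. By \eqref{eq:decay} and Lemma \ref{lem:orbits}(a), for $x=y$ the elements with $d(\gamma x,x)\geq lh$ contribute $O(l^{-1}\orb(x,h))$ to this integral.

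For (b) it suffices to prove a lower bound $c\,\orb(x,h)$ when $|X(x)|^2+t^2=1$. Suppose that this fails along a sequence. Pass to a subsequence along which Lemma \ref{lem:orbits}(b) applies, the metrics, $\rho$ and $t$ converge, and $X(x)\to v$. The vector $v$ is normal to the limit orbit. It is fixed by the stabilizer of $0$ in $V\cdot G'$, by the invariance of $X$ and the bound on $h\nabla X$. Let $G'$ act on $V^\perp\simeq\R^n/V$, and let $\mathcal T$ be the average over $G'$ of the distribution $f\mapsto\partial_vf(0)+tf(0)$ on $V^\perp$. Integration of $\mathcal J_\rho$ over $V$ restricts its Fourier transform to $V^\perp$. Hence the left side of (b), divided by $\orb(x,h)$, tends to a positive multiple of
\[
\int_{V^\perp}|\widehat{\mathcal T}(\xi)|^2\,\delta(|\xi|^2-\rho)\,d\xi .
\]
So $\widehat{\mathcal T}$ vanishes on the sphere, and therefore on its complexification. By \cite[Theorem 7.3.2]{Ho}, $\mathcal T=(\Delta-\rho)\mathcal T_1$ with $\mathcal T_1$ of compact support. The orbit $G'\cdot0$ has codimension at least $n-q\geq2$ in $V^\perp$. Its complement is connected and $\mathcal T_1$ is analytic there, so $\mathcal T_1$ is supported on the orbit. If $\mathcal T_1\neq0$, then $\mathcal T$ has transversal order at least two, which is false. Thus $\mathcal T=0$. Testing on constants gives $t=0$. By the slice theorem there is an invariant function with gradient $v$ at $0$, and testing on it gives $v=0$. This is a contradiction.

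For (c), write $\tr(KAK\Im\Psi)=h^{\kappa-n}\int_MI_h(x)\,d\vol_g$, where $h^\kappa I_h(x)$ is the integral over $G$ of the kernel of $AK\Im\psi(H_*)K$ at $(\gamma x,x)$. At a principal point, integration along the orbit gives
\[
I_h(x)=\frac{\pi(2\pi)^{\kappa-n}}{\vol(G\cdot x)}\int_{\Omega_x}a\,\delta(|\xi|^2-e^{2u_*(x)})\,d\xi+o(1).
\]
At every point, $|I_h(x)|\leq Ch^{-\kappa}\orb(x,h)$. This is at most $Ch^{n-\kappa}$ times the diagonal of the kernel of $e^{-h^2\Delta_{g_0}}P$ with respect to $d\vol_{g_0}$. The latter majorant converges almost everywhere to a multiple of $1/\vol_{g_0}(G\cdot x)$. Its integral converges to the integral of the limit, because $\tr(e^{-t\Delta_{g_0}}P)\sim(4\pi t)^{-(n-\kappa)/2}\vol(M/G)$ by \cite{Do,BH}. So the majorants converge in $L^1$, and we may integrate the asymptotics of $I_h$. The denominator is the case $A=1$.
\end{proof}

\section{The local Weyl law at polynomial scales. The first main theorem}\label{sec:MT1}

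We now show that long times contribute very little to the kernel of the resolvent.

\begin{theorem}[First Main Theorem]\label{thm:MT1}
Let $h^{3\alpha}\leq\eta\leq h^{2\alpha}$, and let $Z$ be a deterministic invariant operator on $L^2(M)$ with $\|Z-i\eta\|\leq\eta/2$. Then, overwhelmingly,
\[
\sup_{x,y}\big|\big((H-Z)^{-1}P-\Psi\big)(x,y)\big|\leq\eps .
\]
\end{theorem}

Split $u$ into the independent parts $u_0=u_{\leq\beta^2/h}$ and $u_1=u-u_0$. Overwhelmingly $\|u_1\|_{C^2}\leq h^{\alpha-3}$. Put
\[
J=(1+i\beta^2H(u_0)/h)^{-1},\qquad
\theta_1=J^n+\frac{i\beta^2}h\sum_{l=1}^nJ^l\,\big(Q'(u_0)u_1\big)\,J^{n+1-l}.
\]
This is the expansion of $\theta(H)$ to first order in $u_1$. By the resolvent identity,
\begin{equation}\label{eq:born}
\|\theta(H-Z)-\theta_1\|\leq Ch^{2\alpha-8}.
\end{equation}

\begin{lemma}\label{lem:spread}
Fix $u_0$ with $\|u_0\|_{C^2}\leq L+2$. Overwhelmingly with respect to $u_1$, one has $\|\1_{B}\theta_1k_y\|\leq h^{25\alpha}$ for all $y$ and all balls $B$ of radius $\beta^6$.
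\end{lemma}

\begin{proof}
Let $B'$ be the concentric ball of radius $\beta^4$. With $U$ the propagator of $H(u_0)$, we have $J^l=\int_0^\infty U(\beta^2t)\,t^{l-1}e^{-t}\,dt/(l-1)!$. Lemma \ref{lem:prop} with $b=\beta$ yields
\begin{equation}\label{eq:J}
\|\1_{B'}J^lk_z\|\leq C\beta^{n/4}\quad(l\geq n/2,\ z\in M),\qquad
\|\1_BJ^lk_z\|\leq C\beta^{n/4}\quad(l\geq1,\ z\notin B').
\end{equation}
Indeed, times $\beta^2t\geq\beta$ contribute $O(h^\infty)$. In the first case, the times below $\beta^3$ have total weight $O(\beta^{l})$. In the second case, the times below $\beta^5$ contribute $O(h^\infty)$ by \eqref{eq:speed}. For the remaining times \eqref{eq:disp} applies. This settles the term $J^n$.

Write $u_1=u_2+u_3$, where $u_2$ contains the frequencies up to $\beta^{1/10}/h$. Overwhelmingly both parts have $C^2$-norm at most $1$. For $|t|\leq1$, Lemma \ref{lem:prop} applies to the potential $Q(u_0)+tQ'(u_0)u_2$ with $b=\beta^{1/20}$. Hence the vector $\1_B\theta(H(u_0)-tQ'(u_0)u_2)k_y$ has norm $O(\beta^{n/80})$. Its second derivative in $t$ is $O(h^{-2})$, so its first derivative at $0$ is $O(h^{-2}\beta^{n/160})$. This is the contribution of $u_2$.

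It remains to bound $\1_BJ^lV_3f$, where $V_3=Q'(u_0)u_3$ and $f=J^{n+1-l}k_y$. By ellipticity, $J^l(1-K)$ is $(h/\beta^2)^l$ times a bounded pseudodifferential operator, in a calculus with expansions in powers of $\beta^2$. Therefore
\[
\|\1_BJ^l(1-K)V_3f\|\leq C(h/\beta^2)^l\|\1_{B'}f\|+O(h^\infty)\leq C\beta^{n/4},
\]
where we use \eqref{eq:J} if $l<n/2$. By \eqref{eq:u}, the covariance operator of $V_3$ on $L^2(d\mu)$ has norm at most $Ch^{-n}(h\beta^{-1/10})^{2s}\leq\beta^{-n/10}$. Consequently
\[
\E\|\1_BJ^lKV_3f\|^2\leq\beta^{-n/10}\int\|\1_BJ^lk_z\|^2|f(z)|^2\,d\mu(z)\leq C\beta^{2n/5}.
\]
Here \eqref{eq:J} bounds the first factor unless $l<n/2$ and $z\in B'$, and in that case it bounds the integral of the second. The vector $\1_BJ^lKV_3f$ is Gaussian, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MT1}]
It suffices to prove the bound without $P$ and to average over $G$. Put $R_Z=(H-Z)^{-1}$ and $\theta=\theta(H-Z)$. Then $R_Z=\psi(H-Z)+\theta R_Z\theta$, and $\|\psi(H-Z)-\psi(H_*)\|\leq\eps$. By \eqref{eq:born} and $\|R_Z\|\leq2h^{-3\alpha}$,
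\[
\theta R_Z\theta=\theta R_Z\theta_1+\theta_1R_Z(\theta-\theta_1)+O(h^{\alpha-16}).
\]
We estimate $F=\langle k_x,\theta R_Z\theta_1k_y\rangle$. Since $\theta_1$ equals its transpose, the same argument applies to the transpose of the second term.

\emph{Step 1: independent phases.}
Let $r=\beta^6=h^{1/(5\alpha)}$. Choose a maximal $r$-separated family of orbits, and let $\mathcal U_j(t)$ be the $tr$-neighborhood of the $j$-th orbit. The sets $\mathcal U_j(4)$ have bounded overlap, and each is covered by $O(r^{-q})$ balls of radius $r$. Partition $M$ into sets $\mathcal C_j\subset\mathcal U_j(1)$.

Mollification gives invariant functions $0\leq\tilde b_j\leq1$, supported in $\mathcal U_j(4)$ and equal to $1$ on $\mathcal U_j(2)$, with $|\nabla^l\tilde b_j|\leq C_lr^{-l}$. Put $b_j=\exp(1-1/\tilde b_j)$. These functions have the same properties. By distinguishing whether or not $\tilde b_j\geq h^{1/4}$, one also finds
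\begin{equation}\label{eq:glaeser}
h^2(|\nabla b_j|+|\Delta b_j|)\leq o(1)\,b_j+O(h^\infty).
\end{equation}
Projecting $b_j$ to the frequencies $\leq\beta^2/h$ changes it by $O(h^\infty)$ in $C^\infty$, and we do so. The map $(t_j)\mapsto h^{1/2}\sum t_jb_j$ from $\ell^2$ to the Cameron--Martin space has norm $O(h^{1/2}r^{-\alpha-q/2})=o(1)$. We can therefore realize
\[
u_0=u_0'+h^{1/2}\sum_j\zeta_jb_j,
\]
where $u_0'$, $u_1$ and the standard Gaussians $\zeta_j$ are independent. We fix $u_0'$ with $\|u_0'\|_{C^2}\leq L+1$, and condition on the overwhelming events $\|u_1\|_{C^2}\leq1$ and $\max|\zeta_j|\leq h^{-1/8}$. The $\zeta_j$ remain independent. Let $\varrho$ be their truncated Gaussian density, and $\E_j$ the expectation in $\zeta_j$.

Write $F=\sum F_j$ with $F_j=\langle k_x,\theta R_Z\1_{\mathcal C_j}\theta_1k_y\rangle$. Then
\begin{equation}\label{eq:infl}
\max_j\sup_{\zeta_j}|F_j|\leq h^{20\alpha}\quad\text{overwhelmingly},\qquad\sum_j|\partial_jF|\leq h^{-7\alpha}\quad\text{always}.
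\end{equation}
The first bound follows from Lemma \ref{lem:spread}. For the second, $\partial_jF$ is a sum of boundedly many terms $\langle v,V_jv'\rangle$. Here $v,v'$ do not depend on $j$, $\|v\|\|v'\|\leq C\eta^{-2}h^{-3}$, and the functions $V_j$ satisfy $\sum_j|V_j|\leq C$.

\emph{Step 2: spectral averaging.}
We claim that $\E_jF_j=O(h^\infty)$ if $y\notin\mathcal U_j(4)$. Let $\zeta_j$ become complex, with $0\leq\Im\zeta_j\leq1$. By \eqref{eq:glaeser}, both $Q(u)$ and $Q(u_0)$ have imaginary part at least $ch^{1/2}b_j\Im\zeta_j-O(h^\infty)$. So $F_j$ is holomorphic and polynomially bounded, and we may shift the contour in $\E_j$ to $\Im\zeta_j=1$. The vertical sides contribute $O(h^\infty)$.

On the new contour we use a Combes--Thomas estimate. Let $\Theta\geq0$ equal $1/\beta$ on $\mathcal U_j(1)$ and vanish outside $\mathcal U_j(2)$, with $|h\nabla\Theta|\leq h^{3/4}$. Let $v=e^\Theta Je^{-\Theta}v'$. Pair the equation for $v$ with $v$. Its imaginary and real parts give $\|h\nabla v\|^2\leq C\|v\|^2+\|v\|\|v'\|$ and
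\[
\frac{h}{2\beta^2}\|v\|^2+ch^{1/2}\|\1_{\mathcal U_j(2)}v\|^2\leq\frac h{\beta^2}\|v\|\|v'\|+2h^{3/4}\|\1_{\mathcal U_j(2)}v\|\,\|h\nabla v\|.
\]
The last term is at most $ch^{1/2}\|\1_{\mathcal U_j(2)}v\|^2+Ch\|h\nabla v\|^2$. Hence $\|e^\Theta Je^{-\Theta}\|\leq C$, and $\|e^\Theta\theta_1e^{-\Theta}\|\leq C/h$. As $k_y=O(h^\infty)$ on $\mathcal U_j(2)$, we get $\1_{\mathcal C_j}\theta_1k_y=O(h^\infty)$. This proves the claim. Only boundedly many indices are excluded, so $|\sum_j\E_jF_j|\leq Ch^{20\alpha}$ overwhelmingly.

\emph{Step 3: concentration.}
Let $y_j$ solve $\partial_j(y_j\varrho)=-(F_j-\E_jF_j)\varrho$ and vanish at both ends of the range of $\zeta_j$. The Gaussian tail bound gives $|y_j|\leq C\sup_{\zeta_j}|F_j|$. Integrating by parts against $\overline F|F|^{2l-2}$, we obtain
\[
\E|F|^{2l}\leq2l\,\E\Big[|F|^{2l-2}\max_j|y_j|\sum_j|\partial_jF|\Big]+\E\Big[|F|^{2l-1}\Big|\sum_j\E_jF_j\Big|\Big].
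\]
For $l$ of order $h^{-c}$, H\"older's inequality and \eqref{eq:infl} give $\|F\|_{L^{2l}}\leq h^{6\alpha}$. The theorem follows.
\end{proof}

From now on $R=(H-i\eta)^{-1}P$. Thus $\Im R=\eta RR^*$, and $R^*$ is the complex conjugate of $R$.

\begin{corollary}\label{cor:loc}
Let $h^{3\alpha}\leq\eta\leq h^{2\alpha}$. There is an operator $\Psi'$, depending only on $u_*$, with $\|\Psi'\|_\loc\leq C$ and $\|\Psi'\|\leq C/h$, such that overwhelmingly
\[
\|R-\Psi'\|_\loc\leq\eps,\qquad\eta\|w_yR\|^2\leq C,\qquad\eta\|w_y(1-K)R\|^2\leq\eps .
\]
If $A$ is deterministic and invariant, with $\|A\|\leq C$, then overwhelmingly $\eta\,|(RAR)(x,y)|\leq\eps$.
\end{corollary}

\begin{proof}
By \eqref{eq:ell}, $(1-K)R=E_1P+E_1fR$ and $R(1-K)=PE_1^*+RfE_1^*$, with a function $|f|\leq\eps$. Put $\Psi'=K\Psi K+E_1P+KPE_1^*$. Theorem \ref{thm:MT1} gives $\|R-\Psi'\|_\loc\leq\eps+\eps\|R\|_\loc$, and the first bound follows. The second follows from $\Im R=\eta RR^*$, and the third from the formula for $(1-K)R$. For the last assertion, apply Theorem \ref{thm:MT1} to $Z=i\eta+zA$ on a circle $|z|=c\eta$, and use Cauchy's formula for the derivative at $z=0$.
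\end{proof}

\section{The kinetic equation. The second main theorem}\label{sec:MT2}

\subsection*{Layers}
We extract from $u$ a part that acts on $H$ like an invariant white noise potential. Let $\chi_2\in C_c^\infty(\R)$ be real and equal to $1$ on so large an interval that $\chi_2(h^2\Delta)$ fixes all products of two functions in the range of $K$, up to $O(h^\infty)$. Let $\mathcal E$ be the space of real invariant functions with spectrum in $\supp\chi_2$, and let $\mathsf e_j$ be an orthonormal basis of it. The operator $Q'(u_*)$ is elliptic and invertible, and we put
\[
T=Q'(u_*)^{-1}\chi_2(h^2\Delta).
\]
This is a real invariant pseudodifferential operator of compact microsupport.

A \emph{layer of strength} $\sigma$ consists of a $\sigma$-algebra $\F$ for which $u_*$ is measurable, an $\F$-measurable invariant function $u'$, and a standard Gaussian vector $\zeta\in\mathcal E$ independent of $\F$, such that overwhelmingly
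\[
\|u-u'-\sigma T\zeta\|_{C^2}\leq h^{n/4}.
\]
Layers of any strength $\sigma\leq h^{\alpha+1}$ exist, on a suitable probability space. Indeed, $T:\mathcal E\to H^s(M,g_0)$ has norm $O(h^{n/2-s})=O(h^{-\alpha})$. So, conditionally on $u_*$, the part of $\sigma T\zeta$ with frequencies above $h^{-1/4}$ can be split off from $u-u_*$ as an independent summand. The rest of $T\zeta$, together with two derivatives, has pointwise variance $O(h^{3n/4-1})$. Writing $\zeta=\sqrt{1-t^2}\,\zeta'+t\zeta''$ and adjoining $\zeta'$ to $\F$, one obtains from a layer of strength $\sigma$ a \emph{sublayer} of strength $t\sigma$.

Given a layer, we replace $u$ by $u'+\sigma T\zeta$. This changes $H$ by $O(h^{n/4})$, which affects none of our estimates. We write $\E$ for the expectation given $\F$, and $H_0=\E H$.

We have $\partial_jH=-\sigma W_j$, where $W_j$ is multiplication by $W\mathsf e_j$ and $W=Q'(u)T$. The Gaussian covariance formula reads
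\begin{equation}\label{eq:ibp}
\E[(H-H_0)X]=-\sigma\sum_j\E[\tilde W_j\,\partial_jX],\qquad\tilde W(\zeta)=\int_0^1\E_{\zeta'}W\big(t\zeta+\sqrt{1-t^2}\,\zeta'\big)\,dt .
\end{equation}
Overwhelmingly, the kernels of $W$ and $\tilde W$ differ from that of $\chi_2(h^2\Delta)$ by at most $\eps\,w_y(x)^2$. For an operator $X$ on $\HH$ put $\cS'[X]=\sum_j\tilde W_jXW_j$. Let $\cS[X]$ be the same sum with both $W$ and $\tilde W$ replaced by $\chi_2(h^2\Delta)$. If $W_y$ denotes multiplication by the kernel of $W$ with second variable $y$, then $\cS'[X]=P\int\tilde W_yXW_y\,d\mu(y)\,P$. Since $\int w_y(x)^2d\mu(y)\leq C$, it follows that for $v,v'\in\HH$
\begin{equation}\label{eq:S}
\begin{gathered}
\|\cS[X]\|+\Big\|\sum_jW_jXW_j\Big\|\leq C\|X\|_\loc,\qquad\|\cS'[X]-\cS[X]\|\leq\eps\|X\|_\loc,\\
\sum_j|\langle v,W_jv'\rangle|^2\leq C\int\|w_yv\|^2\|w_yv'\|^2\,d\mu(y).
\end{gathered}
\end{equation}
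By the choice of $\chi_2$ and Parseval's identity, on $\HH$ we also have
\begin{equation}\label{eq:white}
K\,\cS[KXK]\,K=KF_XK,\qquad F_X(x)=X(x,x).
\end{equation}

\subsection*{The kinetic equation}
Let $\eta=\sigma^2/\Lambda\in[h^{3\alpha},h^{2\alpha}]$, where $1\leq\Lambda\leq p^{-70}$. On $\HH$ define
\[
\Sigma=\sigma^2\cS[\E R],\qquad D=(H_0-i\eta-\Sigma)^{-1},\qquad m_x=D^*k_x,\qquad\nu(x)=\E\Im R(x,x).
\]
Note that $\Im\Sigma\geq0$, and that $D$ equals its transpose. By Proposition \ref{prop:Psi} and Corollary \ref{cor:loc}, overwhelmingly $\|\Sigma\|\leq C\sigma^2$ and $\frac32p\leq\nu\leq C$. Let $B$ be an $\F$-measurable self-adjoint operator on $\HH$ with $\|B\|\leq C$, and put
\[
Y=\eta RBR^*,\qquad F(x)=\E Y(x,x).
\]
For $B=1$ we get $Y=\Im R$ and $F=\nu$. Corollary \ref{cor:loc} gives
\begin{equation}\label{eq:Y}
\|Y\|_\loc\leq C,\qquad\|Y-KYK\|_\loc\leq\eps,\qquad\|Yk_x\|+\|R^*k_x\|\leq C\eta^{-1/2}.
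\end{equation}

\begin{lemma}\label{lem:kin}
Overwhelmingly, one has $\E R=D(1+O(\eps))$,
\begin{equation}\label{eq:D}
\|D\|\leq\frac C{p\sigma^2},\qquad cp\leq\sigma^2\|m_x\|^2\leq\frac Cp,\qquad\sigma\|(1-K)m_x\|\leq\eps,
\end{equation}
and
\begin{equation}\label{eq:kin}
Y(x,y)=\E Y(x,y)+O(\eps)=\eta\langle m_x,Bm_y\rangle+\sigma^2\langle Km_x,FKm_y\rangle+O(\eps).
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_jR=\sigma RW_jR$ and $\partial_jY=\sigma(RW_jY+YW_jR^*)$. By \eqref{eq:S}, \eqref{eq:Y} and Corollary \ref{cor:loc},
\[
\sum_j|\partial_jY(x,x')|^2\leq C\sigma^2\sup_{x,x'}\int\big(\eps+\|w_y\Psi'k_x\|\big)^2\|w_yYk_{x'}\|^2\,d\mu(y)\leq C\sigma^2\big(\eps\eta^{-1}+h^{-2}\big)\leq\eps .
\]
So \eqref{eq:conc} gives the first equality in \eqref{eq:kin}, and $\|Y-\E Y\|_\loc\leq\eps$. Also $\|R-\E R\|_\loc\leq\eps$, because $\Psi'$ is $\F$-measurable. By \eqref{eq:S}, we may thus replace $\cS'[R]$ and $\cS'[Y]$ by $\cS[\E R]$ and $\cS[\E Y]$, with errors $\eps$ in norm.

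Take expectations in $(H-i\eta)R=1$ and in $(H-i\eta)Y=\eta BR^*$. By \eqref{eq:ibp},
\begin{align}
(H_0-i\eta)\E R&=1+\sigma^2\E\big[\cS'[R]R\big],\label{eq:dyson}\\
(H_0-i\eta)\E Y&=\eta B\,\E R^*+\sigma^2\E\big[\cS'[R]Y+\cS'[Y]R^*\big].\notag
\end{align}
The first equation gives $\E R=D(1+O(\eps))$. Hence
\begin{equation}\label{eq:Dv}
\|D^*v\|\leq2\,\E\|R^*v\|\quad\text{for $\F$-measurable }v,
\end{equation}
and $\|m_x\|\leq C\eta^{-1/2}$. The second equation and \eqref{eq:Y} then give
\[
\E Y(x,y)=\big\langle m_x,(\eta B+\sigma^2\cS[\E Y])m_y\big\rangle+O(\eps).
\]
Since $D^{-1}=H_*+O(\eps)$, \eqref{eq:ell} gives $\|(1-K)Dv\|\leq C\|v\|+\eps\|Dv\|$, and likewise for $D^*$. This proves the last bound in \eqref{eq:D}. Together with \eqref{eq:white} and \eqref{eq:Y}, it proves \eqref{eq:kin}. The case $B=1$, $x=y$ yields the middle bounds in \eqref{eq:D}.

Finally let $v'=Dv$, and suppose that $\|v\|\leq\sigma\|v'\|$, since otherwise the first bound in \eqref{eq:D} is clear for $v$. Then $\|(1-K)v'\|\leq\eps\|v'\|$, and by \eqref{eq:white}
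\[
\|v\|\|v'\|\geq\langle v',\Im\Sigma\,v'\rangle\geq\sigma^2\big(\langle Kv',\nu Kv'\rangle-\eps\|v'\|^2\big)\geq p\sigma^2\|v'\|^2 .\qedhere
\]
\end{proof}

\subsection*{Relaxation}
Define a state on the bounded operators of $\HH$ by
\[
\tau(B)=\int\nu(x)\langle m_x,Bm_x\rangle\,d\mu(x)\Big/\int\nu(x)\|m_x\|^2\,d\mu(x).
\]

\begin{theorem}[Second Main Theorem]\label{thm:MT2}
If $p^{-3}\leq\Lambda\leq p^{-70}$, then overwhelmingly
\[
\sup_{x,y}\big|\eta(RBR^*)(x,y)-\tau(B)\Im R(x,y)\big|\leq p^{-20}\Lambda^{-1}.
\]
\end{theorem}

\begin{proof}
Subtracting a scalar, we may assume $\tau(B)=0$. Let $S$ be the integral operator with the symmetric kernel $\sigma^2|D(x,y)|^2$, and put $b_B(x)=\eta\langle m_x,Bm_x\rangle$. By Lemma \ref{lem:kin},
\begin{equation}\label{eq:scalar}
F=SF+b_B+O(\eps),\qquad\nu=S\nu+b_1+O(\eps),\qquad|b_B|\leq\frac C{p\Lambda},\quad \frac{cp}\Lambda\leq b_1\leq\frac C{p\Lambda} .
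\end{equation}
In particular $\nu_1=S\nu$ satisfies $p\leq\nu_1\leq C$. The Markov operator $\cP f=S(\nu f)/\nu_1$ has finite rank, and it is self-adjoint for the measure $d\pi=\nu\nu_1\,d\mu$.

\emph{Step 1: $\cP$ has a spectral gap of size at least $cp^{16}$.}
Let $f$ be a real eigenfunction with eigenvalue $1-t\geq1/2$, with $\int f\,d\pi=0$ and $\|f\|=1$. Then $f$ is smooth and invariant, and $\nu_1$ and $\nu_1f$ are band-limited. Consider the following functions of $x$, with values in $L^2(M)$:
\[
\Phi_x=\sigma\nu^{1/2}Km_x,\qquad\Xi_x=(f-f(x))\Phi_x .
\]
Since $|\Phi_x(y)|^2=\sigma^2|D(x,y)|^2\nu(y)$, the Dirichlet form of $\cP$ at $f$ is $\frac12\int\nu(x)\|\Xi_x\|^2d\mu(x)$. Hence $\int\|\Xi_x\|^2d\mu\leq Ct/p$. The function $\nu_1\Xi$ is band-limited in $x$. With $H_*$ acting in $x$, Bernstein's inequality therefore gives $\int\|H_*\Xi_x\|^2d\mu\leq Ctp^{-7}$.

Both $\Phi_x$ and $f\Phi_x$ nearly solve $H_*=0$. Indeed, \eqref{eq:ell} gives $\sigma\|H_*KDk_y\|\leq C\sigma+\eps\sigma\|m_y\|\leq\eps$ for each $y$. Integrating against $\nu(y)f(y)^2$, we get $\int\|fH_*\Phi_x\|^2d\mu(x)\leq\eps$. Moreover $H_*\Phi_x=\sigma\nu^{1/2}KD^*H_*E_2^*\delta_x$, where $\delta_x$ is the Dirac mass relative to $d\mu$. Since $\|w_x^{-1}E_2^*\delta_x\|\leq C$, \eqref{eq:Dv} gives
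\[
\|H_*\Phi_x\|\leq C\sigma\,\E\big(1+\eps\|R^*w_x\|\big)\leq\eps
\]
for each $x$. The Leibniz rule now yields
\begin{equation}\label{eq:leib}
\int\big\|(2h\nabla f\cdot h\nabla-h^2\Delta f)\Phi_x\big\|^2\,d\mu(x)\leq Ctp^{-7}+\eps .
\end{equation}

We bound the left side from below. By \eqref{eq:kin} with $B=1$, one has $\langle\Phi_x,\Phi_y\rangle=\Im\Psi(x,y)+O(p^2)$. By Bernstein's inequality the same holds for the derivatives $h\nabla_x$, $h\nabla_y$. The vector field $X=\nu_1^2\,h\nabla f$ is invariant, normal to the orbits, and band-limited. The Poincar\'e inequality on $M$ gives $p\leq\|f\|_{L^2(\pi)}\leq C\|\nabla f\|$, so $\|X\|\geq cp^4$. Since $X$ is band-limited, $\int\sup_{B(x,h)}|h\nabla X|^2d\mu(x)\leq C\|X\|^2$. For large $C_1$, the points $x$ at which Proposition \ref{prop:Psi}(b) applies to $X$ therefore carry at least half of $\|X\|^2$. At these points the integrand in \eqref{eq:leib} is at least $p|h\nabla f(x)|^2\geq cp|X(x)|^2$. Hence $cp^9\leq Ctp^{-7}+\eps$, which proves the claim.

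\emph{Step 2.}
Now let $f=F/\nu$. Then $|f|\leq C$, and \eqref{eq:scalar} gives $\|f-\cP f\|_\infty\leq Cp^{-2}\Lambda^{-1}$. Put $f_l=\cP(\frac{1+\cP}2)^lf$ with $l=\lceil p^{-17}\rceil$. Then $\|f-f_l\|_\infty\leq Cp^{-19}\Lambda^{-1}$. By Step 1, and because $\cP:L^2(\pi)\to L^\infty$ is polynomially bounded, $f_l$ is constant up to $O(h^\infty)$.

To identify the constant, integrate the first equation of \eqref{eq:scalar} against $\nu$, and use the second equation and the symmetry of $S$. This gives
\[
\int f\nu b_1\,d\mu=\int\nu b_B\,d\mu+O(\eps N)=O(\eps N).
\]
As $\nu b_1\geq cp^2/\Lambda$, we conclude that $|f|\leq Cp^{-19}\Lambda^{-1}$. Inserting $F=f\nu$ into \eqref{eq:kin}, and using $\|\Phi_x\|\leq C$, proves the theorem.
\end{proof}

\section{Statement and proof of the main result}\label{sec:MR}

Let $a\in C_c^\infty(T^*M)$ be real and invariant, and either even or odd in $\xi$. It has an invariant self-adjoint quantization $A$ of compact microsupport, which is real in the even case and purely imaginary in the odd case. In the odd case $\tau_0(A)=0$. Put
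\[
A_0=K(A-\tau_0(A))K,\qquad\eta_1=p^{70}h^{2\alpha+2}.
\]
Then $A_0$ depends only on $u_*$, and $\tr(A_0\Im\Psi)=0$. The kernel of $A$ decays rapidly off the diagonal, so for every operator $X$
\begin{equation}\label{eq:tr}
|\tr(A_0X)|\leq CN\sup|X(x,y)| .
\end{equation}
We first prove a variance bound in a short spectral window.

\begin{proposition}\label{prop:var}
For $\eta=\eta_1$, overwhelmingly $\eta_1\tr\big((A_0\Im R)^2\big)\leq p^{48}N$.
\end{proposition}

\begin{proof}
Take a layer of strength $h^{\alpha+1}$, so that $\Lambda=p^{-70}$, and let $Y=\eta RA_0R^*$. We have $\eta\|RK\|_\HS^2\leq CN$, and $\eta\|(1-K)RK\|_\HS^2\leq\eps N$ by \eqref{eq:ell}. With Theorem \ref{thm:MT1} and \eqref{eq:tr}, this gives
\[
\int Y(x,x)\,d\mu=\eta\tr(A_0R^*K^2R)=\tr(A_0\Im R)+O(\eps N)=O(\eps N).
\]
Since $\Im R(x,x)\geq p$, Theorem \ref{thm:MT2} shows first that $|\tau(A_0)|\leq Cp^{49}$, and then that $|Y(x,y)|\leq Cp^{49}$. Corollary \ref{cor:loc}, applied to $KAK$ and $K^2$, gives $\eta|(RA_0R)(x,y)|\leq\eps$. Now use \eqref{eq:tr} in the identity
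\[
2\eta\tr\big((A_0\Im R)^2\big)=\Re\tr(A_0Y)-\eta\Re\tr(A_0RA_0R).\qedhere
\]
\end{proof}

This controls most states in the window. A weaker layer lets us pass to all of them.

\begin{proposition}\label{prop:all}
Overwhelmingly, every $v\in\HH\cap H^2(M)$ with $\|v\|=1$ and $\|Hv\|\leq h^{3\alpha}$ satisfies $|\langle v,Av\rangle-\tau_0(A)|\leq Cp^{1/2}$.
\end{proposition}

\begin{proof}
Take a new layer, with $\sigma^2=p^{30}\eta_1$, and put $\eta=p^{30}\sigma^2$. Then $\eta\geq h^{3\alpha}$. Let $R,D,m_x,\tau$ refer to these parameters. On $\HH$ put $R_1=(H-i\eta_1)^{-1}$ and $\Pi=\1_{[-\eta_1,\eta_1]}(H)$. These are functions of $\zeta$, and
\[
\Pi\leq2\eta_1\Im R_1,\qquad1-\Pi\leq2\Re(1+i\eta_1R_1).
\]

\emph{Step 1: the exceptional states have small weight.}
The transpose of \eqref{eq:dyson}, written for $R_1$, gives $1+i\eta_1\E R_1=(\E R_1)H_0+O(p^{30})$. Moreover $H_0m_x=Pk_x+O(\sigma^2)m_x$, while $\|(\E R_1)k_x\|\leq C\eta_1^{-1/2}\leq Cp^{14}\|m_x\|$ by \eqref{eq:D}. Hence $\|(1+i\eta_1\E R_1)m_x\|\leq Cp^{14}\|m_x\|$, and
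\[
\E\,\tau(1-\Pi)\leq Cp^{14}.
\]
By \eqref{eq:D}, every $B\geq0$ satisfies $\tau(B)\leq Cp^{-4}\sigma^{-2}N^{-1}\tr B$. By Proposition \ref{prop:var}, overwhelmingly $\|\Pi A_0\Pi\|_\HS^2\leq Cp^{48}\eta_1N$, and so $\tau((\Pi A_0\Pi)^2)\leq Cp^{14}$.

By Markov's inequality, we can thus choose an $\F$-measurable value $\zeta_0$ such that, with $\Pi_0=\Pi(\zeta_0)$,
\[
B=(1-\Pi_0)+(\Pi_0A_0\Pi_0)^2\qquad\text{satisfies}\qquad\tau(B)\leq Cp^{14}.
\]
For instance, adjoin to $\F$ a sequence of independent copies of $\zeta$ and take the first good one. The operator $B$ is real and non-negative, and it no longer depends on $\zeta$. By \eqref{eq:D}, also $\tau(KBK)\leq Cp^{14}$. Theorem \ref{thm:MT2} and \eqref{eq:Y}, together with complex conjugation, give overwhelmingly
\begin{equation}\label{eq:small}
\eta\|RKBKR^*\|_\loc+\eta\|R^*KBKR\|_\loc\leq Cp^{10}.
\end{equation}

\emph{Step 2: the exceptional states decay.}
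Take a sublayer of strength $\sigma'$, where $\sigma'^2=p^{-2}\eta$, and let $\E'$ be the corresponding expectation. Consider the operator $\mathcal R=B^{1/2}KRKB^{1/2}$. It acts in a space of dimension $O(N)$ that does not depend on the sublayer. Lemma \ref{lem:kin} for the sublayer gives $\|\E'\mathcal R\|\leq Cp/\eta$. Next,
\[
\sum_j\partial_j\mathcal R\,\partial_j\mathcal R^*=\sigma'^2B^{1/2}KR\Big(\sum_jW_j\,RKBKR^*\,W_j\Big)R^*KB^{1/2}.
\]
By \eqref{eq:S} and \eqref{eq:small}, this has norm at most $C\sigma'^2\eta^{-3}p^{10}=Cp^8\eta^{-2}$. The same holds with the factors in the other order. By \eqref{eq:conc}, overwhelmingly $\|\mathcal R\|\leq Cp/\eta$.

For $v$ as in the statement, write $v=R(H-i\eta)v$. Then
\[
\|B^{1/2}Kv\|^2\leq4\eta^2\|B^{1/2}KR\|^2=4\eta\|\Im\mathcal R\|\leq Cp .
\]
So $(1-\Pi_0)Kv$ and $\Pi_0A_0\Pi_0Kv$ have norm $O(p^{1/2})$, whence $\langle Kv,A_0Kv\rangle=O(p^{1/2})$. Since $\|(1-K)v\|\leq\eps$ by \eqref{eq:ell}, the proposition follows.
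\end{proof}

We can now state the main result. Pseudodifferential operators in it act on half-densities.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let a compact Lie group $G$ act smoothly on a closed connected manifold $M$ of dimension $n$. Assume that $\alpha\geq C_0(\dim G+1)$ and $n\geq C_0\alpha^2$, and let $u$ be the Gaussian field \eqref{eq:u}. Then, almost surely, $u\in C^k(M)$ for all $k<\alpha$, and the following holds simultaneously for all smooth invariant metrics $g$.

Put $\tilde g=e^{2u}g$. Let $\lambda_j\to\infty$, and let $\phi_j\in H^2(M)$ be invariant functions, normalized in $L^2(M,\tilde g)$, with
\[
\|(\Delta_{\tilde g}-\lambda_j^2)\phi_j\|\leq\lambda_j^{-3\alpha}.
\]
Then $\langle\phi_j,A\phi_j\rangle\to\int\sigma_A\,d\omega_{\tilde g}$ for every classical pseudodifferential operator $A$ of order $0$. In particular, $\tilde g$ is quantum uniquely ergodic on $M/G$.
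\end{theorem}

\begin{proof}
Fix $L$, a symbol $a$ as above, and $\delta>0$. For a smooth invariant metric $g$, let $\mathcal B(g,h)$ be the event that $\|u_*\|_{C^2}\leq L$ and that some invariant unit vector $v$ with $\|Hv\|\leq h^{3\alpha}$ satisfies $|\langle v,Av\rangle-\langle a\rangle_u|>\delta$. By Propositions \ref{prop:all} and \ref{prop:Psi}(c),
\begin{equation}\label{eq:prob}
\mathbb P(\mathcal B(g,h))\leq\exp(-h^{-c})
\end{equation}
for small $h$, uniformly on compact sets of metrics. Each metric then has a $C^\infty$-neighborhood $\mathcal W$ on which \eqref{eq:prob} holds for all $h$ below a common threshold. Otherwise it would fail along sequences $h_j\to0$ and $g_j\to g$, and $\{g_j\}\cup\{g\}$ is compact.

Choose $l$ with $4\alpha n/(l-2)<c/2$. Shrink $\mathcal W$ so that its members are uniformly positive and bounded in $C^l$. By the entropy bound for balls in $C^l$ \cite{KT}, $\mathcal W$ contains a subset $\mathcal W_h$ that is $h^{4\alpha}$-dense for the $C^2$-norm and has at most $\exp(Ch^{-c/2})$ elements. By the Borel--Cantelli lemma, almost surely no event $\mathcal B(g',h)$ with $g'\in\mathcal W_h$ occurs once the integer $1/h$ is large.

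Countably many sets $\mathcal W$ cover the space of smooth invariant metrics. Let $L$ and $1/\delta$ run through the positive integers, and $a$ through a countable family whose span is dense among the invariant test functions. We obtain a single event of probability one. We may also assume that $u_*\to u$ in $C^2$ on this event.

Now let $g,\lambda_j,\phi_j$ be as in the statement. Put $h=1/\lfloor\lambda_j\rfloor$ and $g_j=(h\lambda_j)^2g$. Then $g_j\to g$ and $h^2\Delta_{g_j}=\lambda_j^{-2}\Delta_g$. Let $v_j$ be the normalization of $e^{c_nu}\phi_j$. By \eqref{eq:conj}, $\|Hv_j\|=O(h^{3\alpha+2})$ for the operator $H$ built from $g_j$. By ellipticity, $v_j$ is bounded in the semiclassical Sobolev space of order two. Hence $\|Hv_j\|\leq h^{3\alpha}\|v_j\|$ also for the nearest metric $g'\in\mathcal W_h$, where $\mathcal W$ is a member of the cover that contains $g$. It follows that $\langle v_j,Av_j\rangle\to\langle a\rangle_u$ for every $a$ in our family.

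Every semiclassical measure of $(v_j)$ is a $G$-invariant probability measure, so it is determined by these limits. It is therefore proportional to $\delta(|\xi|_g^2-e^{2u})\,d\Omega$. Finally, the half-density $\phi_j\,|d\vol_{\tilde g}|^{1/2}$ is a constant multiple of $e^uv_j\,|d\vol_g|^{1/2}$, and
\[
e^{2u}\,\delta(|\xi|_g^2-e^{2u})=\delta(|\xi|^2_{\tilde g}-1).
\]
So the semiclassical measure of $(\phi_j)$ is $\omega_{\tilde g}$. It has mass one and is carried by the unit cosphere bundle, which gives the assertion for classical operators.
\end{proof}

\section{On the set of quantum uniquely ergodic metrics}\label{sec:app}

Since the null set in Theorem \ref{thm:main} does not depend on $g$, one sample of $u$ yields a large family of metrics.

\begin{corollary}\label{cor:cone}
There is an absolute constant $C$ such that the following holds whenever $n\geq C(k+\dim G+1)^2$. The space of invariant $C^k$ metrics on $M$ contains a dense convex cone, all of whose members are quantum uniquely ergodic on $M/G$. For each of these metrics, the measures $|\phi_j|^2d\vol$ of the normalized invariant eigenfunctions, pushed forward to $M/G$, converge weakly to the normalized Riemannian measure of the principal stratum.
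\end{corollary}

\begin{proof}
Take $\alpha=\max(k+1,C_0(\dim G+1))$, and fix $u$ as in Theorem \ref{thm:main}. The metrics $e^{2u}g$, with $g$ smooth and invariant, form a convex cone. It is dense, because for any invariant $C^k$ metric $g'$ the metric $e^{-2u}g'$ is a $C^k$-limit of smooth invariant ones. The last assertion is \eqref{eq:que} for multiplication operators.
\end{proof}

Corollary \ref{cor:cone} applies to the unit sphere of every orthogonal representation of a given group $G$ of large enough dimension, whatever its orbit types. For $k\geq2$, the metrics obtained can have sectional curvature arbitrarily close to $1$.

It also applies to compact locally symmetric spaces $\Gamma\backslash\mathbf G/\mathbf K$ of large dimension, where $\mathbf G$ is a linear semisimple group, $\mathbf K$ is a maximal compact subgroup, and the uniform lattice $\Gamma$ may have torsion. By Selberg's lemma such a space is the quotient of a closed manifold by a finite group. Its locally symmetric metric is thus a $C^k$-limit of quantum uniquely ergodic metrics. This holds also in higher rank, where the geodesic flow of the limit is not ergodic.

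\begin{remark}\label{rem:smooth}
The function $u$ cannot in general be smooth. If it were, $e^{2u}g$ would run through all smooth invariant metrics. For $M=S^n$ and trivial $G$ these include the round metric, whose highest weight spherical harmonics concentrate on a great circle. We do not know the largest $k$ for which Corollary \ref{cor:cone} holds in a given dimension.
\end{remark}

\end{document}
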